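\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{quest}{Question}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\bZ}{\mathbf Z}
\newcommand{\bQ}{\mathbf Q}
\newcommand{\bR}{\mathbf R}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}

\begin{document}

\title{Highly convex sequences contain very large Sidon sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that for every $h$ and $\epsilon>0$ there is $k$ such that every long $k$-convex sequence of $n$ real numbers contains a $B_h$ set of size $n^{1-\epsilon}$. It follows that, for large $k$, such a sequence has no additive basis of size less than $n^{1-\epsilon}$. For a fixed sequence such as the non-integer powers $j^\alpha$, both exponents are $1-o(1)$.
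\end{abstract}

\maketitle

\section{Introduction}

Convex sequences are expected to have little additive structure. The best known form of this principle is a conjecture of Erd\H{o}s, that a convex set $A$ of $n$ reals has $n^{2-o(1)}$ sums and differences. Cushman, Demeter and Wu \cite{CDW} recently reached the exponents $8/5$ and $5/3$.

Two stronger forms of the principle are false. Call $B$ a \emph{basis} for $A$ if $A\subset B+B$. Ruzsa and Zhelezov \cite{RZ} found convex sets with a basis of size $O(n^{1/2})$. Bloom, F\"uhrer and Roche-Newton \cite{BFR} asked how large a Sidon subset a convex set must have, and showed that the answer lies between $n^{77/150-o(1)}$ and $O(n^{3/4})$. Their lower bound comes from an estimate for the additive energy, and even a perfect energy estimate would give only $n^{2/3}$ in this way. The basis problem is hard for specific sequences too. Erd\H{o}s and Newman \cite{EN}, who introduced it, proved that the first $n$ squares need a basis of size $n^{2/3-o(1)}$. For $d$th powers, Alon, Bukh and Sudakov \cite{ABS} obtained an exponent which tends to $3/4$ as $d\to\infty$.

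We show that both stronger forms become true in the limit of high convexity. Call $a_1,\dots,a_n$ \emph{$k$-convex} if all its differences of order $k+1$ are positive. This includes the $k$-convex sequences of Hanson, Roche-Newton and Rudnev \cite{HRR}, who also require the lower differences to be positive. A \emph{$B_h$ set} is a set whose $h$-fold sums are distinct up to the order of the summands, and a Sidon set is a $B_2$ set.

\begin{thm}\label{thm:main}
For every $h\ge2$ and $\epsilon>0$ there is $k_0$ with the following property. If $k\ge k_0$ and $n\ge n_0(h,\epsilon,k)$, then every $k$-convex sequence of $n$ real numbers contains a $B_h$ set of size at least $n^{1-\epsilon}$.
\end{thm}

For bases this gives the following bound.

\begin{thm}\label{thm:basis}
For every $\epsilon>0$ there is $k_0$ with the following property. If $k\ge k_0$ and $n\ge n_0(\epsilon,k)$, then every basis $B\subset\R$ for a $k$-convex sequence of length $n$ has $|B|\ge n^{1-\epsilon}$.
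\end{thm}

Earlier work on higher convexity concerns sumsets and energies. For $A$ which is $k$-convex in the sense of \cite{HRR}, that paper gives $|2^kA-(2^k-1)A|\gg n^{k+1}$, and Bradshaw, Hanson and Rudnev \cite{BHR} give $|2^kA|\gg n^{k-1}$. In both bounds the exponent is logarithmic in the number of summands. Theorem \ref{thm:main} implies the nearly maximal growth $|hA|\ge n^{h-\epsilon}$, at the price of a large $k$ which our proof does not make explicit.

In the fourth section we apply both theorems to infinite sequences and to product sets.

\section{Notation}

We use the following conventions.
\begin{enumerate}
\item $[\ell]=\{1,\dots,\ell\}$ and $\Delta a(x)=a(x+1)-a(x)$.
\item $X\ll Y$, $Y\gg X$ and $X=O(Y)$ mean $|X|\le CY$, where $C$ may depend on the fixed parameters.
\item $v_p$ is the $p$-adic valuation and $\omega(u)$ is the number of prime factors of $u$. We use repeatedly that $C^{\omega(u)}=\ell^{o(1)}$ when $u\le\ell^{O(1)}$.
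\item An integer $s\ge2$ and a real $0<\delta<1/10$ are fixed. A \emph{short vector} on a set $X$ is a nonzero integer vector $(c_x)_{x\in X}$ with $\sum|c_x|\le s$.
\item $\partial=d/dx$. A \emph{differential module} is a finite-dimensional vector space with an integrable connection; see \cite{PuS}. It is \emph{trivial} if it has a basis of horizontal vectors. Subquotients of a trivial module are trivial, and its submodules are direct summands.
\end{enumerate}

\section{Main Result}

On a short interval a highly convex sequence is very close to a polynomial $f$ with rapidly decreasing coefficients. The determinant method confines the integer solutions of $\sum c_if(x_i)\approx0$ to a few varieties. Those on which two coordinates are algebraically dependent are easy to avoid. On the remaining ones $f$ satisfies a functional equation, as $\log x$ does on $x_1x_2=x_3x_4$. We show that such an equation forces certain polynomial values at the $x_i$ to share prime factors, and we choose our set so that they do not. Zhelezov \cite{Z} excluded relations among the logarithms of an arithmetic progression in this way, using large primes which divide only one of the chosen terms.

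\subsection*{Two counting lemmas}

The first lemma is the method of Bombieri and Pila \cite{BP} and Pila and Wilkie \cite{PW}, applied to nearby points as in Habegger \cite{Ha}. It uses the Yomdin--Gromov lemma \cite{Bu,PW}: a semialgebraic set $S\subset[0,1]^r$ of dimension less than $r$ is covered by the images of $O(1)$ maps $(0,1)^{r-1}\to[0,1]^r$ of class $C^b$ whose derivatives of order at most $b$ are bounded by $1$. The constant depends only on $r$, $b$ and the complexity of $S$, that is, on the number and degrees of the defining polynomials.

\begin{lem}\label{lem:det}
For $r\ge1$ and $\theta>0$ there is $D$ with the following property. Let $S\subset\R^r$ be semialgebraic of dimension less than $r$. Then the points of $[\ell]^r$ within distance $\ell^{-4D}$ of $S$ are covered by the zero sets of $O(\ell^\theta)$ nonzero integer polynomials of degree at most $D$, with coefficients of size $\ell^{O(1)}$. The implied constants depend only on $r$, $\theta$ and the complexity of $S$.
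\end{lem}

\begin{proof}
Put $m=\binom{D+r}{r}$ and $b=\lceil4rD/\theta\rceil$, and take $D$ so large that $b^{r-1}\le m/2$. Parametrise $(2\ell)^{-1}S\cap[0,1]^r$ as above, and cut the domains into $O(\ell^\theta)$ cubes of side at most $\ell^{-\theta/r}$.

Take $m$ of our points $z$ which lie near the part of $S$ coming from one cube. Each monomial of degree at most $D$ in $z/2\ell$ equals a Taylor polynomial of degree less than $b$ in the $r-1$ parameters, up to an error $O(\ell^{-4D})$. So the $m\times m$ matrix of these monomials is within $O(\ell^{-4D})$ of a bounded matrix of rank at most $m/2$, and its determinant is $O(\ell^{-2Dm})$. The determinant of the monomials in $z$ itself is then an integer of size $O(\ell^{-Dm})$, which is zero for large $\ell$. Hence the monomial vectors of all the points belonging to one cube span a proper subspace, and Cramer's rule gives the required polynomial.
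\end{proof}

We also need Hilbert's irreducibility theorem in the uniform form of Paredes and Sasyk \cite[Theorem 1.1]{PS}. If $\Phi\in\Z[x,y]$ is irreducible over $\Q$, with $\deg_y\Phi\ge2$ and coefficients of size at most $H$, then
\begin{equation}\label{eq:hit}
\#\{x\in[N]:\Phi(x,y)\text{ is reducible in }\Q[y]\}\ll_{\deg\Phi}(1+\log H)^6N^{1/2}.
\end{equation}

\begin{lem}\label{lem:primes}
Fix $C\ge1$ and an integer $e\ge2$. Let $P\in\Z[x]$ be primitive, nonconstant and without repeated roots, with degree at most $C$ and coefficients of size at most $\ell^C$. Let $1\le q\le\ell^C$ be an integer. The following hold for large $\ell$.
\begin{enumerate}
\item[(a)] For $\gg\ell$ values $x\in[\ell]$, the number $P(x)$ is nonzero and has a prime factor greater than $\ell^{1-\delta}$.
\item[(b)] Let $u(x)$ be the product of the primes $p\nmid q$ with $e\nmid v_p(P(x))$, and put $u(x)=1$ if $P(x)=0$. Then $u(x)>\ell^{1-3\delta}$ for all but at most $\ell^{1-\delta}$ values $x\in[\ell]$.
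\end{enumerate}
\end{lem}

\begin{proof}
Let $m=\deg P$. Part (a) is Chebyshev's argument. By Gauss's lemma, $v_p(P(x))=\sum_\alpha v_p(x-\alpha)$ for integers $x$, where $\alpha$ runs over the integral roots of $P$ in $\overline{\Q}_p$. For each $p\le\ell^{1-\delta}$ and each such $\alpha$, discard one $x_0\in[\ell]$ which maximises $v_p(x_0-\alpha)$. The other $x$ satisfy $v_p(x-\alpha)\le v_p(x-x_0)$, and $\sum_{x\ne x_0}v_p(x-x_0)\le\ell/(p-1)$. Also discard the $x$ within $\ell^{1-\delta/2}$ of a complex root.

We have discarded $o(\ell)$ numbers. Over the remaining ones,
$$\sum\log|P(x)|\ge(1-\delta/2-o(1))\,m\ell\log\ell .$$
By Mertens' theorem the primes up to $\ell^{1-\delta}$ contribute at most $(1-\delta+o(1))m\ell\log\ell$ to this sum. Each term is $O(\log\ell)$, and (a) follows.

For (b), fix a squarefree $u\le\ell^{1-3\delta}$ and suppose that $u(x)=u$ and $P(x)\ne0$. Then $x$ lies in one of at most $m^{\omega(u)}$ classes $b$ modulo $u$. Moreover $P(x)=wy^e$, where $w$ is free of $e$th powers and composed of primes dividing $uq$. So there are $\ell^{o(1)}$ choices of $(b,w)$. The polynomial $wy^e-P(b+u\tau)$ in $\tau,y$ is irreducible by Eisenstein's criterion, so \eqref{eq:hit} leaves $\ell^{o(1)}(\ell/u)^{1/2}$ values of $x$. The sum over $u$ is at most $\ell^{1-3\delta/2+o(1)}$.
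\end{proof}

\subsection*{Functional equations}

Let $F$ be a field of characteristic zero. Let $V\subset\mathbb A^t$ be a geometrically irreducible variety over $F$ whose coordinates $x_1,\dots,x_t$ are nonconstant and pairwise algebraically independent, and put $K=F(V)$. Suppose that the $F$-derivations of $K$ extend to a field $\Omega\supset K$, compatibly with $K$-linear combinations and brackets. Suppose also that there are elements $g_i=g_i^{(0)},g_i^{(1)},g_i^{(2)},\ldots$ of $\Omega$ such that
\begin{equation}\label{eq:abel}
g_1+\dots+g_t=0,\qquad \xi g_i^{(j)}=g_i^{(j+1)}\,\xi x_i\quad\text{for every derivation }\xi .
\end{equation}
Thus $g_i$ behaves as a function of $x_i$, and operators in $F(x)[\partial]$ act on it. Let $K_i$ be the algebraic closure of $F(x_i)$ in $K$. Let $\cM_i$ and $\cN_i$ be the spans of $g_i^{(0)},g_i^{(1)},\dots$ over $K_i$ and over $K$, respectively.

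Equations of this kind are the abelian relations of web geometry. The elimination in the next proof is Abel's; see Pirio \cite{Pi}. The lemma is close to the theorem of Fazoli and Pereira \cite{FP} that abelian relations are Liouvillian, and we prove the version that we need.

\begin{lem}\label{lem:modules}
In this situation the following hold.
\begin{enumerate}
\item[(i)] $\cN_i$ has finite dimension, and $\cN_i=K\otimes_{K_i}\cM_i$.
\item[(ii)] If $\cM'$ is a composition factor of $\cM_1$, then $K\otimes\cM'$ is a subquotient of $\cN_i$ for some $i\ge2$, and $\cM'$ becomes trivial over $\overline{K_1}$.
\item[(iii)] The monic operator of least order in $F(x)[\partial]$ which kills $g_1$ is a product of factors $\partial-u'/u$, with each $u$ algebraic over $F(x)$.
\end{enumerate}
\end{lem}

\begin{proof}
For $i\ge2$ choose a derivation $\xi_i$ with $\xi_ix_1=1$ and $\xi_ix_i=0$. Applying $\xi_2\cdots\xi_t$ to $\sum g_i=0$ expresses $g_1^{(t-1)}$ as a $K$-linear combination of the $g_i^{(j)}$ with $j\le t-2$. The same holds for each $g_i^{(t-1)}$. So the span of the $g_i^{(j)}$ with $j\le t-2$ is stable under all derivations, and it contains every $\cN_i$.

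The derivations which kill $x_i$ also kill $\cM_i$, and their common kernel in $K$ is $K_i$. Apply them to a shortest $K$-linear relation among elements of $\cM_i$, normalised to have one coefficient $1$. All its coefficients must lie in $K_i$, which proves (i). Applying them to the reduced echelon basis of a submodule of $\cN_i$ shows in the same way that the submodule is spanned by its intersection with $\cM_i$.

Hence $K\otimes\cM'$ is a simple subquotient of $\cN_1\subset\cN_2+\dots+\cN_t$. By the Jordan--H\"older theorem it is a subquotient of one $\cN_i$ with $i\ge2$. Complete $x_1,x_i$ to a transcendence basis of $K$ and let $\xi=\partial/\partial x_1$. This derivation kills $\cM_i$. So $\cN_i$, and with it $K\otimes\cM'$, is trivial for the single derivation $\xi$. Thus the linear system defining the horizontal vectors of $\cM'$ has a fundamental matrix with entries in $K$. Specialising the other members of the transcendence basis to general values in $\overline F$ gives a fundamental matrix which is algebraic over $K_1$. This proves (ii).

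Finally, $\overline{F(x_1)}\otimes_{F(x_1)}\cM_1$ is a direct sum of conjugates of $\overline{K_1}\otimes_{K_1}\cM_1$, so all its composition factors are trivial. A composition series of the submodule generated by $g_1$ gives the factorisation in (iii).
\end{proof}

\begin{lem}\label{lem:degree}
For all $t$ and $D$ there is $d$ with the following property. Let $F$ and $V$ be as above, with $\deg V\le D$, and let $c_1,\dots,c_t\in F^\times$. If $g\in F[x]$ and $\sum c_ig(x_i)=0$ on $V$, then $\deg g<d$.
\end{lem}

\begin{proof}
Otherwise there are examples $F_\nu,V_\nu,g_\nu$ with $d_\nu=\deg g_\nu\to\infty$. We may assume that each $F_\nu$ is algebraically closed, and that the same coordinates form a transcendence basis for every $\nu$. Let $F$ and $\Omega$ be the ultraproducts of the fields $F_\nu$ and $F_\nu(V_\nu)$ along a nonprincipal ultrafilter. As the degrees of the $V_\nu$ are bounded, those coordinates also form a transcendence basis of $K=F(x_1,\dots,x_t)\subset\Omega$. The partial derivatives with respect to them act on $\Omega$, and the classes of the elements $c_ig_\nu^{(j)}(x_i)$ satisfy \eqref{eq:abel}.

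Let $\cL$ be the operator of Lemma \ref{lem:modules}(iii), and let $m$ be its order. For algebraic $u$, the Puiseux expansion of $u'/u$ at infinity is $\rho/x$ plus smaller powers of $x$, where $\rho\in\Q$. Hence
$$\cL x^\lambda=\bigl(\chi(\lambda)+O(1/x)\bigr)x^{\lambda-m}$$
for a monic polynomial $\chi\in\Q[\lambda]$. For almost all $\nu$, the corresponding operator over $F_\nu(x)$ kills $g_\nu$ and has the same $\chi$. Comparing leading terms gives $\chi(d_\nu)=0$ for infinitely many $\nu$, which is impossible.
\end{proof}

For solutions which are not polynomials we use their singularities. Let $\cL\in F(x)[\partial]$ be monic of order $m$. Call $\alpha\in\overline F$ \emph{mild} if, for some $e\ge1$, the operator $\cL$ has $m$ independent solutions in $\overline F[[(x-\alpha)^{1/e}]]$. Conjugates of a mild point are mild.

\begin{lem}\label{lem:sing}
In the situation of \eqref{eq:abel}, suppose that $K_1=F(x_1)$. Suppose that $\cL$ is the monic operator of least order which kills $g_1$, and that it kills every $g_i$. Let $P\in F[x]$ be a common denominator of its coefficients.
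\begin{enumerate}
\item[(a)] Let $P_0\in F[x]$ be irreducible, with roots which are not mild. Then $\prod_{i\ge2}P(x_i)$ vanishes at every point of $V(\overline F)$ at which $P_0(x_1)$ vanishes.
\item[(b)] Suppose that all points are mild and that $\cL$ is not a right divisor of a power of $\partial$. Then there are an irreducible $P_0\in F[x]$ and integers $e,i\ge2$ such that, on any resolution of singularities of $V\setminus\{P(x_i)=0\}$, the divisor of $P_0(x_1)$ is divisible by $e$.
\end{enumerate}
\end{lem}

\begin{proof}
Put $\cN=\cN_2+\dots+\cN_t$ and fix a composition series of $\cM_1$. The modules $\cN$ and $\cN_i$, the subquotients of Lemma \ref{lem:modules}(ii) and the maps between them are described by finitely many matrices over $K$. Choose a smooth dense open set $U\subset V$ on which these matrices are regular and have constant rank.

By an \emph{arc} we mean a point $\gamma\in V(\overline F[[\tau]])$ whose generic point lies in $U$ and along which $x_1$ is nonconstant. Substitution turns our modules into differential modules $\gamma^*\cN,\gamma^*\cN_i,\dots$ over $\overline F((\tau))$, and it preserves the inclusions and quotients. A \emph{solution} of such a module is a linear map to $\overline F((\tau))$ which commutes with $d/d\tau$. Suppose that $P(x_i)\ne0$ at $\tau=0$. Then the generators $g_i^{(0)},\dots,g_i^{(m-1)}$ of $\gamma^*\cN_i$ satisfy a first order system with coefficients in $\overline F[[\tau]]$. Therefore
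\begin{equation}\label{eq:regular}
\gamma^*\cN_i\text{ is trivial, and its solutions send }g_i\text{ into }\overline F[[\tau]].
\end{equation}

(a) Suppose that $V$ has a point at which $x_1=\alpha$ and $P(x_i)\ne0$ for all $i\ge2$. A branch of a curve through this point which meets $U\setminus\{x_1=\alpha\}$ gives an arc centred there. We may parametrise it so that $x_1=\alpha+\tau^e$. By \eqref{eq:regular}, $\gamma^*\cN$ is trivial. So its submodule $\gamma^*\cN_1$ has $m$ independent solutions, and each extends to a solution $\sigma$ of $\gamma^*\cN$. By \eqref{eq:regular} again,
$$\sigma(g_1)=-\sum_{i\ge2}\sigma(g_i)\in\overline F[[\tau]].$$
Since $g_1$ generates $\gamma^*\cN_1$, these series are $m$ independent solutions of $\cL$. Thus $\alpha$ is mild.

(b) By Lemma \ref{lem:modules}(ii), the entries of a fundamental matrix of a composition factor $\cM'$ of $\cM_1$ generate a finite Galois extension of $\overline F(x)$. Let $e(\cM',\alpha)$ be its ramification index over $\alpha\in\overline F$. Then $\cM'$ becomes trivial over $\overline F((\tau))$, with $x=\alpha+\tau^j$, exactly when $e(\cM',\alpha)\mid j$. The index does not change when $\alpha$ is conjugated over $F$.

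Suppose first that all the indices equal $1$. The affine line has no nontrivial connected unramified cover, so every $\cM'$ is trivial over $\overline F(x)$. We claim that $\cM_1$ is too. Suppose that, going up a composition series over $\overline F(x)$, we have found horizontal vectors $v_1,\dots,v_j$. We can take the next basis vector $w$ with $\partial w=\sum r_iv_i$, where $r_i\in\overline F(x)$. As every $\alpha$ is mild, the module spanned by $v_1,\dots,v_j,w$ is trivial over the Puiseux series at $\alpha$. So each $r_i$ has a primitive among these series, and its residue at $\alpha$ is zero. Therefore each $r_i$ has a rational primitive, and $w$ can be corrected to a horizontal vector. This proves the claim. All solutions of $\cL$ are now rational functions, and by mildness they are polynomials. So $\cL$ is a right divisor of a power of $\partial$, contrary to assumption.

Hence $e=e(\cM',\alpha)\ge2$ for some $\cM'$ and $\alpha$. Let $P_0$ be the minimal polynomial of $\alpha$, and take $i$ from Lemma \ref{lem:modules}(ii). Suppose that $P_0(x_1)$ vanishes to order $j>0$ along a prime divisor of the resolution. A transversal curve through a general point of the divisor gives an arc with $x_1=\alpha'+\tau^j$, where $P_0(\alpha')=0$, and with $P(x_i)\ne0$ at $\tau=0$. By \eqref{eq:regular}, the subquotient $\gamma^*(K\otimes\cM')$ of $\gamma^*\cN_i$ is trivial. Thus $e\mid j$.
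\end{proof}

\subsection*{Short intervals}

The next lemma is the core of the proof. It places no restriction on the degree of $f$ or on its coefficients of order less than $d$.

\begin{lem}\label{lem:local}
There are positive integers $d$ and $M$, depending only on $s$ and $\delta$, with the following property. Let $\ell\ge M$, and let $f=\sum b_jx^j$ be a real polynomial with
\begin{equation}\label{eq:decay}
b_d=1,\qquad |b_j|\le\ell^{-(1+\delta)(j-d)}\quad(j>d).
\end{equation}
Then there is $X\subset[\ell]$ with $|X|\ge\ell^{1-5\delta}$ such that $|\sum c_xf(x)|>\ell^{-M}$ for every short vector $c$ on $X$.
\end{lem}

\begin{proof}
Put $\theta=\delta/4s$, and let $D_1$ bound the degrees in Lemma \ref{lem:det} for all $r\le s$. Start from $\mathbb A^t$ with $t\le s$, and repeatedly replace a variety $W$ by an irreducible component of a proper intersection of $W$ with a hypersurface of degree at most $\max(D_1,s\deg W)$. Call the varieties obtained in this way \emph{reachable}. By B\'ezout's theorem their degrees are at most some $D_2=D_2(s,\delta)$. Take $d$ from Lemma \ref{lem:degree}, valid for $D_2$ and all $t\le s$.

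\medskip
\emph{Step 1: passing to a limit.} Call a short vector on $[\ell]$ a \emph{relation} if $|\sum c_xf(x)|\le\ell^{-M}$. Suppose that for every $M$ there is a counterexample $(\ell,f)$.

We may assume that $b_0,\dots,b_{d-1}$ have size $\ell^{O(1)}$, with an exponent independent of $M$. Indeed, attach to each relation the integer vector $v=(\sum c_xx^j)_{0\le j<d}$. Its entries are $O(\ell^d)$, and $\sum_{j<d}b_jv_j=O(\ell^d)$ by \eqref{eq:decay}. Apply Cramer's rule to a maximal independent family of these vectors. It gives new coefficients of size $\ell^{O(1)}$ for which all the sums $\sum_{j<d}b_jv_j$ are unchanged, so every relation remains one.

Take the ultraproduct of the counterexamples along a nonprincipal ultrafilter. Now $\ell$ and $M$ are infinite elements of ${}^*\Z$, the polynomial $f$ is internal, and every internal $X\subset[\ell]$ with $|X|\ge\ell^{1-5\delta}$ carries a relation. Implied constants are standard from now on.

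Call $y\in{}^*\R$ \emph{moderate} if $|y|\le\ell^C$ for some standard $C$, and \emph{negligible} if $|y|\le\ell^{-C}$ for all standard $C$. The moderate numbers modulo the negligible ones form Robinson's asymptotic field $\bR$. Let $\bZ$ be the ring of moderate elements of ${}^*\Z$, and let $\bQ$ be its field of fractions. Then $\bQ$ is a subfield of both ${}^*\Q$ and $\bR$. Polynomials and varieties over $\bQ$ are meant in the ordinary sense, with standard degrees.

\medskip
\emph{Step 2: the power series of $f$.} For an integer $0\le z\le\ell$, the Taylor coefficients of $f$ at $z$ of standard order are moderate. They define a series $f_z\in\bR[[x-z]]$. We claim that an operator $\mathcal A\in\bQ[x][\partial]$ which kills one $f_z$ kills them all.

Write $\psi=\mathcal Af=\sum\psi_jx^j$. By \eqref{eq:decay}, $|\psi_j|\le\ell^{C-(1+\delta/2)j}$ for all $j$ and some standard $C$. So the terms with $i>N$ contribute at most $\ell^{C+1-\delta N/4}$ to
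$$\frac{\psi^{(j)}(z)}{j!}=\sum_{i\ge j}\binom ij\psi_iz^{i-j}.$$
If $\psi_i$ is negligible for all standard $i$, it follows that $\mathcal Af_z=0$ for every $z$. Otherwise, let $j$ be the largest standard index which maximises the standard part of $\log_\ell(|\psi_j|\ell^j)$. Then the term $\psi_j$ dominates the sum for every $z$, and $\mathcal Af_z$ is never zero. This proves the claim. The same estimate shows that if $f_0$ is a polynomial, then each $f_z$ is its expansion at $z$. Its degree is then at least $d$.

If some nonzero operator in $\bQ(x)[\partial]$ kills $f_0$, let $\cL$ be the monic one of least order. Let $P\in\bZ[x]$ be a primitive common denominator of its coefficients. If moreover $\cL$ has a point which is not mild, fix one, let $P_0\in\bZ[x]$ be its primitive minimal polynomial, and put
$$Y=\{x\in[\ell]:P_0(x)\ne0\text{ has a prime factor greater than }\ell^{1-\delta}\}.$$
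In all other cases put $Y=[\ell]$. By Lemma \ref{lem:primes}(a), $|Y|\gg\ell$.

\medskip
\emph{Step 3: the induction.} Consider an internal set $Z$ of tuples, each with distinct entries from $[\ell]$. A set $E\subset[\ell]$ and a graph $\Gamma$ on $[\ell]$ \emph{block} $Z$ if every tuple in $Z$ has an entry in $E$ or two entries adjacent in $\Gamma$. Define the \emph{cost}
$$\kappa(Z)=\min\left(\frac{|E|}{\ell^{1-\delta}}+\frac{|\Gamma|}{\ell^{1+4\delta}}\right),$$
where $|\Gamma|$ counts edges and the minimum is over internal pairs which block $Z$. The cost is subadditive.

Fix nonzero integers $c_1,\dots,c_t$ with $\sum|c_i|\le s$, and put $G(x)=\sum c_if(x_i)$. Let $Z$ be the set of $z\in Y^t$ with distinct entries and $|G(z)|\le\ell^{-M}$. We shall prove that
\begin{equation}\label{eq:cost}
\kappa(Z\cap V)\ll_V\ell^{\theta\dim V}
\end{equation}
for irreducible varieties $V\subset\mathbb A^t$ over $\bQ$. If $f_0$ is a polynomial we prove this for reachable $V$ only, and otherwise for all $V$.

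This will finish the proof. Indeed, take $V=\mathbb A^t$ and sum over the finitely many choices of $(c_i)$. All relations on $Y$ are then blocked by a pair with $|E|\ll\ell^{1-3\delta/4}$ and $|\Gamma|\ll\ell^{1+17\delta/4}$. By Tur\'an's theorem, $Y\setminus E$ contains an internal independent set of size $\gg\ell^{1-17\delta/4}$. It carries no relation, which is a contradiction.

We prove \eqref{eq:cost} by induction on $r=\dim V$. A nonzero polynomial in one variable has $O(1)$ zeros, and one in two variables has $O(\ell)$ zeros in $[\ell]^2$. So the cost is $O(1)$ unless the coordinates on $V$ are transcendental and pairwise algebraically independent over $\bQ$. We assume that they are, so that in particular $r\ge1$.

Choose coordinates $x_I=(x_j)_{j\in I}$ which form a transcendence basis of $K=\bQ(V)$. For $i\notin I$, let $\Phi_i(x_I,x_i)$ be an irreducible polynomial over $\bQ$ which vanishes on $V$. Its degree is at most $\deg V$. The polynomial $J=\prod_{i\notin I}\partial\Phi_i/\partial x_i$ does not vanish identically on $V$, and has degree at most $s\deg V$. By induction it suffices to treat $Z'=\{z\in Z\cap V:J(z)\ne0\}$. For $j\in I$, the vector field
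$$\xi_j=J\frac{\partial}{\partial x_j}-\sum_{i\notin I}J\,\frac{\partial\Phi_i/\partial x_j}{\partial\Phi_i/\partial x_i}\,\frac{\partial}{\partial x_i}$$
has polynomial coefficients and kills every $\Phi_i$. For a finite word $w$ in the letters of $I$, possibly empty, let $\xi_w$ be the corresponding product of vector fields. Call $z\in Z'$ \emph{flat} if $\xi_wG(z)$ is negligible for every $w$.

\medskip
\emph{Step 4: there is no flat point.} Let $D$ be the degree from Lemma \ref{lem:det} for $r$ and $\theta$. For standard $N$, let $G_N$ be obtained from $G$ by truncating $f$ at degree $N$. Let $S(N,w,j)$ be the projection to the coordinates $x_I$ of
$$\{x\in{}^*\R^t:\ \Phi_i=0\ (i\notin I),\quad J\ne0,\quad \xi_wG_N=0,\quad \xi_j\xi_wG_N\ne0\}.$$
It is semialgebraic of standard complexity. Its dimension is less than $r$ by the implicit function theorem. We claim that for each $z\in Z'$ the point $z_I$ is within $\ell^{-4D}$ of one of these sets.

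Since $G(z)$ is negligible and $z$ is not flat, there are $w$ and $j$ such that $\xi_wG(z)$ is negligible and $\xi_j\xi_wG(z)$ is not. Put $H=\xi_wG_N$. By \eqref{eq:decay} there is a standard $C\ge1$ with the following properties for all large standard $N$. Both $|J(z)|$ and $|\xi_jH(z)|$ are at least $\ell^{-C}$. On the unit ball about $z$, the length of $\xi_j$ and the functions $|\xi_jJ|$ and $|\xi_j^2H|$ are at most $\ell^C$.

Take $N$ so large that also $|H(z)|\le\ell^{-4D-5C}$. Follow the integral curve of $\xi_j$ through $z$ for time $\ell^{-4D-3C}$ in both directions. The curve stays in $\{\Phi_i=0\}$ and within $\ell^{-4D}$ of $z$. Along it, $J$ and $\xi_jH$ change by at most $\ell^{-2C}$. Therefore $H$ is monotone on the curve and changes by at least $\frac12\ell^{-4D-4C}$ in each direction. So $H$ has a zero on the curve, which proves the claim.

The ultraproduct is countably saturated, so finitely many of the sets $S(N,w,j)$ serve for the whole internal set $Z'$. By Lemma \ref{lem:det}, $Z'$ is covered by an internal family of $O(\ell^\theta)$ hypersurfaces $\Psi(x_I)=0$, where $0\ne\Psi\in\bZ[x_I]$ has degree at most $D_1$. Choose the member for which $\kappa(Z\cap V\cap\{\Psi=0\})$ is greatest. It does not contain $V$, so this cost is $O(\ell^{\theta(r-1)})$ by induction. Subadditivity gives \eqref{eq:cost}.

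\medskip
\emph{Step 5: there is a flat point $z^0$.} As $J(z^0)\ne0$, this is a smooth $\bQ$-point of $V$ with local coordinates $x_I-z^0_I$. In particular $V$ is geometrically irreducible. In these coordinates $\xi_j$ is a unit times $\partial/\partial x_j$, so flatness says that
$$\sum_ic_if_{z^0_i}(x_i)=0\quad\text{in }\bR[[x_I-z^0_I]].$$
If $f_0$ were a polynomial, then $\sum c_if_0(x_i)$ would vanish on the reachable variety $V$, viewed over $\bR$. This contradicts Lemma \ref{lem:degree}. So $f_0$ is not a polynomial, and by induction we may discard any proper closed subset of $V$ defined over $\bQ$. We show that what remains of $Z\cap V$ has cost $O(1)$.

We are in the situation of \eqref{eq:abel}, with $F=\bQ$, with $\Omega$ the field of fractions of $\bR[[x_I-z^0_I]]$, and with $g_i=c_if_{z^0_i}(x_i)$. Substitution of the nonzero series $x_i-z_i^0$ is injective. So by Lemma \ref{lem:modules} and Step 2, the operator $\cL$ exists and is the minimal operator of every $g_i$. There are three cases.

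\emph{Case 1: $K_1\ne\bQ(x_1)$.} Some $y\in K$ satisfies $\Phi(x_1,y)=0$, where $\Phi$ is irreducible over $\bQ$, has coefficients in $\bZ$, and has $\deg_y\Phi\ge2$. It is absolutely irreducible, because $\bQ$ is algebraically closed in $K$. For $z\in Z\cap V$ outside a proper closed subset, $\Phi(z_1,y)$ has degree at least $2$ and a root in $\bQ$. By \eqref{eq:hit}, $z_1$ lies in a set $E$ of size $\ell^{1/2+o(1)}$.

\emph{Case 2: $K_1=\bQ(x_1)$ and some point is not mild.} Let $P_0$ be the polynomial which defines $Y$. By Lemma \ref{lem:sing}(a) and the Nullstellensatz, there is an identity
$$q\prod_{i\ge2}P(x_i)^N=P_0(x_1)R(x)\quad\text{on }V,$$
with $N$ standard, $0\ne q\in\bZ$ and $R\in\bZ[x_1,\dots,x_t]$. For $x\in Y$, let $p(x)>\ell^{1-\delta}$ be the largest prime factor of $P_0(x)$. The identity shows that $Z\cap V$ is blocked by
$$E=\{x\in Y:p(x)\mid q\},\qquad\Gamma=\bigl\{\{x,y\}:x\in Y,\ p(x)\mid P(y)\bigr\}.$$
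A primitive polynomial of standard degree has $O(1)$ roots modulo each prime, and $q$ has $O(1)$ prime factors greater than $\ell^{1-\delta}$. Hence $|E|\ll\ell^\delta$ and $|\Gamma|\ll\ell^{1+\delta}$.

\emph{Case 3: $K_1=\bQ(x_1)$ and all points are mild.} Since $f_0$ is not a polynomial, Lemma \ref{lem:sing}(b) applies. It gives $e$, $i$ and $P_0$, which we take to be primitive in $\bZ[x]$. By Hironaka's theorem \cite{Hi}, there is a projective birational morphism $\pi:W\to V\setminus\{P(x_i)=0\}$ over $\bQ$ with $W$ smooth. By the lemma, $W$ has a finite open cover on each member of which $P_0(x_1)$ is a unit times the $e$th power of a regular function. These data involve finitely many elements of $\bQ$. So the projective morphism, the cover, the units and the identities are all defined over $\bZ[1/q]$ for some positive $q\in\bZ$.

Let $z\in Z\cap V$ lie in the dense open set over which $\pi$ is an isomorphism and $P_0(x_1)\ne0$. Let $p$ be a prime of ${}^*\Z$ which does not divide $qP(z_i)$. By the valuative criterion of properness, $z$ lifts to a point of $W$ over the valuation ring $\{y\in\bQ:v_p(y)\ge0\}$. This point lies in one member of the cover, and so $e\mid v_p(P_0(z_1))$.

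Define $u(x)$ as in Lemma \ref{lem:primes}(b), using $P_0$, $q$ and $e$. We have just shown that $u(z_1)\mid P(z_i)$. Our points are therefore blocked by
$$E=\{x:u(x)\le\ell^{1-3\delta}\},\qquad\Gamma=\bigl\{\{x,y\}:x\notin E,\ u(x)\mid P(y)\bigr\}.$$
By Lemma \ref{lem:primes}(b), $|E|\le\ell^{1-\delta}$. The polynomial $P$ has at most $\ell^{o(1)}$ roots modulo the squarefree moderate number $u(x)$, so $|\Gamma|\le\ell^{1+3\delta+o(1)}$.

In each case the cost is $O(1)$. This proves \eqref{eq:cost} and the lemma.
\end{proof}

\subsection*{The whole sequence}

It remains to cut a convex sequence into pieces to which Lemma \ref{lem:local} applies, and to prevent relations between different pieces.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Put $s=2h$ and $\delta=\min(\epsilon/8,1/11)$. Take $d$ and $M$ from Lemma \ref{lem:local}, and let $k$ satisfy $2\delta(k-d)\ge d+M+1$.

If $\Delta^{j+1}a$ has constant sign on an interval, then $\Delta^ja$ changes sign there at most once. After passing to $\gg n$ consecutive terms, we may thus assume that each $\Delta^ja$ with $j\le k+1$ is nonzero and of constant sign. Relabel these terms as $a(0),\dots,a(n-1)$. Reversing and negating the sequence if necessary, we may also assume that $\Delta^da$ is positive and increasing. It suffices to find a set $X$ of $\gg n^{1-7\delta}/\log^2n$ indices such that $\sum c_xa(x)\ne0$ for every short vector on $X$. For $u\in\Z$ define the \emph{block}
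$$\Lambda_u=\{0\le y\le n-k-2:\ 2^u\le\Delta^da(y)<2^{u+1}\}.$$
Each block is an interval.

We first treat one block, of length $L\ge L_0$ for a large constant $L_0$. Let $b$ be any sequence which differs from $a$ by a polynomial of degree less than $d$. We claim that there is a set $X_u\subset\Lambda_u+d$ such that
\begin{equation}\label{eq:block}
|X_u|\gg L^{1-7\delta},\qquad\Bigl|\sum c_xb(x)\Bigr|\ge2^un^{-M-1}
\end{equation}
for all short vectors $c$ on $X_u$.

Suppose that $|g|\le T$ on an interval and that $\Delta g$ is monotone. Comparing $\Delta g$ with its averages on either side gives $|\Delta g|\le2T/w$ at distance at least $w$ from the ends. Iterating with $w=\lfloor L/4k\rfloor$, we get $|\Delta^jb|\ll2^uL^{d-j}$ on the middle third of $\Lambda_u$ for $d\le j\le k$. Let $y$ be the first point of the middle third, and put $\ell=\lfloor L^{1/(1+2\delta)}\rfloor$. For $x\in[\ell]$, Newton's formula gives
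$$b(y+x)=\sum_{j<k}\Delta^jb(y)\binom xj+O\bigl(2^u\ell^kL^{d-k}\bigr).$$
By the choice of $k$, the error is $O(2^u\ell^{-M-1})$. In the main term, the coefficient of $x^d$ is $\Delta^db(y)/d!+O(2^u/L)$, which has order $2^u$. The coefficient of $x^j$ for $j>d$ is $O(2^uL^{d-j})$. After division by the coefficient of $x^d$, the main term therefore satisfies \eqref{eq:decay}. Lemma \ref{lem:local} now gives \eqref{eq:block}.

If some block has length at least $n/\log^2n$, we take $b=a$ and are done. Assume that all blocks are shorter. Let $P$ be the polynomial of degree less than $d$ which agrees with $a$ at $0,\dots,d-1$, and take $b=a-P$. Then
$$b(x)=\sum_{y=0}^{x-d}\binom{x-y-1}{d-1}\Delta^da(y),$$
and so
\begin{equation}\label{eq:size}
2^u\le b(x)\le2^{u+1}n^d\qquad(x\in\Lambda_u+d).
\end{equation}
In particular \eqref{eq:block} also holds for nonempty blocks of length less than $L_0$, with $X_u$ a single point.

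Next we locate the numbers $\sum c_xP(x)$ for short vectors $c$. They have the form $\lambda\cdot v$, where $\lambda\in\R^d$ is fixed and $v\in\Z^d$ has $\|v\|_\infty\le sn^d$. Choose independent vectors $v_1,\dots,v_d$ in this box greedily, each time minimising $T_i=|\lambda\cdot v_i|$. For a nonzero $v$ in the box, let $i$ be least such that $v$ is in the span of $v_1,\dots,v_i$. The greedy choice and Cramer's rule give $T_i\le|\lambda\cdot v|\le n^{O(1)}T_i$. Thus every nonzero $|\sum c_xP(x)|$ lies in one of $d$ intervals $[T_i,n^{O(1)}T_i]$.

Put $C=M+d+2$. Discard each block $\Lambda_u$ for which $[2^un^{-C},2^un^C]$ meets one of these intervals. This removes $O(\log n)$ blocks, and so $O(n/\log n)$ indices. Among the remaining blocks keep those with $u$ in one residue class modulo $\lceil C\log_2n\rceil$, chosen so that their total length is $\gg n/\log n$. Let $X$ be the union of the corresponding sets $X_u$. Then $|X|\gg n^{1-7\delta}/\log n$.

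Let $c$ be a short vector on $X$, and let $u$ be greatest such that $c$ is nonzero on $X_u$. By \eqref{eq:size}, the lower blocks contribute $O(2^un^{-M-2})$ to $\sum c_xb(x)$. So by \eqref{eq:block} and \eqref{eq:size}, the absolute value of this sum lies in $[2^un^{-C},2^un^C]$. It cannot equal $|\sum c_xP(x)|$, and therefore $\sum c_xa(x)\ne0$.
\end{proof}

For bases we use the graph of representations, as in \cite{EN,ABS}, and combine it with a bound for graphs without even cycles, as in \cite{Z}. Bondy and Simonovits \cite{BS} proved that a graph with $m$ vertices and no cycle of length $2h$ has at most $100hm^{1+1/h}$ edges.

\begin{proof}[Proof of Theorem \ref{thm:basis}]
We may assume that $\epsilon<1$. Take $h>2/\epsilon$. By Theorem \ref{thm:main}, the sequence contains a $B_h$ set $A'$ with $|A'|\ge n^{1-\epsilon/2}$. Form a bipartite graph on two copies of $B$, with one edge $(b,b')$ for each $a\in A'$, chosen so that $b+b'=a$. In a cycle of length $2h$, the labels of the two sets of alternate edges would have equal sums. These labels are distinct elements of a $B_h$ set, so there is no such cycle. Hence $n^{1-\epsilon/2}\le100h(2|B|)^{1+1/h}$, which gives $|B|\ge n^{1-\epsilon}$ for large $n$.
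\end{proof}

\section{The case of infinite sequences}

Many natural sequences are convex or concave to all orders. For them the loss in the exponent tends to zero.

\begin{thm}\label{thm:infinite}
Let $a_1,a_2,\dots$ be real numbers. Suppose that, for infinitely many $k$, the differences $\Delta^{k+1}a$ are eventually positive or eventually negative. Then for each fixed $h$ the first $n$ terms contain a $B_h$ set of size $n^{1-o(1)}$, and every basis for them has size at least $n^{1-o(1)}$.
\end{thm}

\begin{proof}
Given $\epsilon$, choose such a $k\ge k_0$. Omit finitely many terms, change the sign if necessary, and apply Theorems \ref{thm:main} and \ref{thm:basis}.
\end{proof}

This covers $a_j=j^\alpha$ for every real $\alpha\notin\{0,1,2,\dots\}$, as well as $j\log j$, $\log j!$ and the harmonic numbers.

The uniformity of Theorem \ref{thm:basis} also has a multiplicative consequence. Let $\Phi$ be a nonconstant real polynomial of bounded degree. The derivative of $\log|\Phi|$ of order $k+1$ is a nonzero rational function with $O(k)$ zeros and poles. So one of the sequences $\pm\log|\Phi(j)|$ is $k$-convex on $\gg n$ consecutive indices in $[n]$. If each of $\Phi(1),\dots,\Phi(n)$ is a product of two elements of a set $B$, it follows that $|B|\ge n^{1-o(1)}$, uniformly in the coefficients of $\Phi$. For linear $\Phi$ and sets of natural numbers, a sharper bound is proved in \cite{Z}.

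\section{Discussion}

The exponent $1-\epsilon$ in Theorem \ref{thm:main} cannot be replaced by $1$ for any $k$. Up to sign, the sequence $\log j$ is $k$-convex for every $k$, and Erd\H{o}s \cite{E} showed that its Sidon subsets have at most $(1+o(1))n/\log n$ elements. The order of convexity must also grow with $h$, since counting sums shows that a $B_h$ subset of $\{j^{k+1}:j\le n\}$ has size $O(n^{(k+1)/h})$.

Both main theorems fail for $k=1$ and small $\epsilon$, by \cite{BFR,RZ}. Our compactness argument gives no information for any particular $k$, and it does not bear on Erd\H{o}s's conjecture for ordinary convex sets. This leaves two natural questions.

\begin{quest}
Is there $c>0$ such that every basis for a $2$-convex sequence of length $n$ has size $\gg n^{1/2+c}$?
\end{quest}

\begin{quest}
Can $k_0$ in Theorem \ref{thm:main} be chosen independently of $\epsilon$?
\end{quest}

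\begin{thebibliography}{99}

\bibitem{ABS} N. Alon, B. Bukh and B. Sudakov, \textit{Discrete Kakeya-type problems and small bases}, Israel J. Math. 174 (2009), 285--301.

\bibitem{BFR} T. F. Bloom, J. F\"uhrer and O. Roche-Newton, \textit{Additive structure in convex sets}, arXiv:2509.01568.

\bibitem{BP} E. Bombieri and J. Pila, \textit{The number of integral points on arcs and ovals}, Duke Math. J. 59 (1989), 337--357.

\bibitem{BS} J. A. Bondy and M. Simonovits, \textit{Cycles of even length in graphs}, J. Combin. Theory Ser. B 16 (1974), 97--105.

\bibitem{BHR} P. J. Bradshaw, B. Hanson and M. Rudnev, \textit{Higher convexity and iterated second moment estimates}, arXiv:2104.11330.

\bibitem{Bu} D. Burguet, \textit{A proof of Yomdin--Gromov's algebraic lemma}, Israel J. Math. 168 (2008), 291--316.

\bibitem{CDW} A. Cushman, C. Demeter and S. Wu, \textit{Near optimal three-fold additive energy bound for points on convex curves}, arXiv:2608.12316.

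\bibitem{E} P. Erd\H{o}s, \textit{On sequences of integers no one of which divides the product of two others and on some related problems}, Mitt. Forsch.-Inst. Math. Mech. Univ. Tomsk 2 (1938), 74--82.

\bibitem{EN} P. Erd\H{o}s and D. J. Newman, \textit{Bases for sets of integers}, J. Number Theory 9 (1977), 420--425.

\bibitem{FP} G. Fazoli and J. V. Pereira, \textit{Abelian relations are Liouvillian}, arXiv:2609.21007.

\bibitem{Ha} P. Habegger, \textit{Diophantine approximations on definable sets}, Selecta Math. 24 (2018), 1633--1675.

\bibitem{HRR} B. Hanson, O. Roche-Newton and M. Rudnev, \textit{Higher convexity and iterated sum sets}, arXiv:2005.00125.

\bibitem{Hi} H. Hironaka, \textit{Resolution of singularities of an algebraic variety over a field of characteristic zero, I, II}, Ann. of Math. 79 (1964), 109--326.

\bibitem{PS} M. Paredes and R. Sasyk, \textit{Effective Hilbert's irreducibility theorem for global fields}, arXiv:2202.10420.

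\bibitem{PW} J. Pila and A. J. Wilkie, \textit{The rational points of a definable set}, Duke Math. J. 133 (2006), 591--616.

\bibitem{Pi} L. Pirio, \textit{Abelian functional equations, planar web geometry and polylogarithms}, arXiv:math/0212146.

\bibitem{PuS} M. van der Put and M. F. Singer, \textit{Galois Theory of Linear Differential Equations}, Springer, 2003.

\bibitem{RZ} I. Z. Ruzsa and D. Zhelezov, \textit{Convex sequences may have thin additive bases}, arXiv:1708.04901.

\bibitem{Z} D. Zhelezov, \textit{Product sets cannot contain long arithmetic progressions}, Acta Arith. 163 (2014), 299--307.

\end{thebibliography}
\end{document}
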